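\documentclass[a4paper]{book}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[chapter]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{chapter}
\newcommand{\R}{\mathbb R}
\newcommand{\np}{\nabla^\bot}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\pac}{\pi_{ac}}
\newcommand{\Sl}{\mathsf S\ell}
\newcommand{\bn}{\mathbf n}
\begin{document}
\title{Two Modes Control the Navier-Stokes Equation\\ in Every Smooth Simply Connected Plane Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\chapter{Introduction}

A.~Agrachev and A.~Sarychev showed in \cite{AS05,AS06} that a few Fourier modes control the 2D Navier-Stokes (NS) equation on the torus. S.~Rodrigues \cite{Rod} carried their method over to the rectangle, with eight modes. Both proofs rest on explicit formulas for the interaction of two modes. We take up the question in an arbitrary domain, where no such formula exists.

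Throughout, $\Omega\subset\R^2$ is a bounded, simply connected domain with $C^\infty$ boundary. The system is
\begin{align}
u_t+(u\cdot\nabla)u+\nabla p&=\nu\Delta u+F(x)+v(t,x),\qquad \nabla\cdot u=0&&\text{in }\Omega,\label{ns}\\
u\cdot\bn&=0,\qquad \np\cdot u=0&&\text{on }\partial\Omega,\label{bc}
\end{align}
with $\np=(-\partial_2,\partial_1)$ and $\bn$ the outer normal. Here $\nu>0$ is the viscosity, $F$ is a given force and $v$ is the control. Conditions \eqref{bc} are the Lions conditions used in \cite{Rod,AS08}. The state space is
\[
H:=\{u\in L^2(\Omega)^2\mid \nabla\cdot u=0,\ u\cdot\bn=0\text{ on }\partial\Omega\},
\]
and $\|\cdot\|$ always denotes the $L^2$ norm. The eigenfields of the Stokes operator are the fields $\np\psi$, where $\psi$ is a real eigenfunction of the Dirichlet Laplacian. We call both $\psi$ and $\np\psi$ a \emph{mode}. We fix an orthonormal basis $\psi_1,\psi_2,\dots$ of modes, with eigenvalues $\lambda_1<\lambda_2\le\cdots$.

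\begin{Definition}\label{D:ctrl}
A finite set of modes, spanning $E\subset H$, is {\bf controlling} if the following holds. For all $\nu,T,\varepsilon>0$, all $F,u_0,u_1\in H$ and every orthogonal projection $\Pi$ of finite rank in $H$, there is a piecewise constant control $v:[0,T]\to E$ such that the solution issued from $u_0$ satisfies
\[
\|u(T)-u_1\|<\varepsilon\qquad\text{and}\qquad \Pi u(T)=\Pi u_1 .
\]
\end{Definition}

This contains both $L^2$-approximate controllability and controllability in observed component, in the terminology of \cite{Rod}.

\begin{Theorem}\label{T:two}
In every domain $\Omega$ there is a controlling set of two modes. More precisely, infinitely many eigenvalues have an eigenfunction $\psi$ for which $\{\psi_2,\psi\}$ is controlling. A single mode is never controlling.
\end{Theorem}

For almost every choice of the last mode we can also say exactly what prevents controllability. A \emph{common rotation} of a set of modes is a rotation, other than the identity, that maps $\Omega$ onto itself and leaves each of them invariant. A mode $\psi$ is \emph{isochronous} if the time-$t$ flow of $\np\psi$ is the identity for some $t>0$. Only $\psi_1$ can be isochronous, and it is not when $\lambda_1|\Omega|<8\pi$ (Lemma \ref{L:stream}).

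\begin{Theorem}\label{T:sym}
Each of the following holds for all $k$ in a subset of $\mathbb N$ of density one.
\begin{enumerate}
\item[(a)] The modes $\psi_1,\psi_2,\psi_k$ are controlling if and only if they have no common rotation.
\item[(b)] If $\psi_1$ is not isochronous, the modes $\psi_1,\psi_k$ are controlling if and only if they have no common rotation.
\item[(c)] Fix $j\ge2$ and suppose $\Omega$ is not a disc. The modes $\psi_j,\psi_k$ are controlling provided they have no common rotation and no common nodal arc in $\Omega$.
\end{enumerate}
\end{Theorem}

The closest earlier result is that of Agrachev and Sarychev \cite{AS08}, who obtain controllability for \emph{generic} geometries by analytic perturbation.\footnote{In the arXiv version of \cite{AS08}: eight modes, on a generic simply connected domain with analytic boundary.} The other results on forcing by modes that we know concern special domains with explicit eigenfunctions; see \cite{AS08,PR} and the references there. Recent progress in other directions includes localized forces that are either unrestricted \cite{HLZ} or built from specially designed profiles \cite{BDP,Loc}, and a Stone-Weierstrass approach to saturation on manifolds \cite{BDP2}. To our knowledge, the literature contains no proof that a finite controlling set of modes exists in every domain. Theorem \ref{T:two} gives one of the least possible size.

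Three things are not proved here. We have no bound on the eigenvalue of $\psi$ in Theorem \ref{T:two}. We do not know whether the exceptional sets in Theorem \ref{T:sym} are empty. We do not treat the no-slip condition.

The idea is to avoid computing any interaction of modes. A large multiple of one mode shears the other, and inviscid damping turns it into a wave of arbitrarily high frequency that is still a controlled direction. The flows of the modes move this wave around phase space. Its Reynolds stresses then produce every force, unless a symmetry ties distinct points together.

In Chapter \ref{Ch:cone} we introduce the cone of translations that can be performed in arbitrarily short time. This is the saturation method of \cite{AS06,Rod}, in the scaling form of Glatt-Holtz, Herzog and Mattingly \cite{GHM}. In Chapter \ref{Ch:lin} we show that a mode damps almost all other modes. We use Arnold's energy-Casimir form, whose finite index is exploited by Lin and Zeng \cite{LZ}, together with trace class scattering. Chapter \ref{Ch:sat} contains the main argument, a criterion for the cone to be the whole space. Producing forces from the stresses of fast waves is familiar from convex integration \cite{DS}, and the use of potential flows in the last step goes back to Coron \cite{Cor}. Chapter \ref{Ch:end} deduces the two theorems.

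\chapter{Attainable Translations.}\label{Ch:cone}

\section{The Spaces and the Operators $A$ and $B$.}
Let $\Lambda=-\Delta$ with Dirichlet conditions, $G=\Lambda^{-1}$ and $\{f,g\}=\np f\cdot\nabla g$. We put $u[f]:=\np Gf$ and call $f$ the vorticity of $u[f]$; the sign is immaterial. Every $\ell\in H$ is $\np\chi$ for a unique $\chi\in H^1_0$, and $(\ell,u[f])=\int\chi f$.

The Stokes operator is $A\np\chi=\np\Lambda\chi$. Let $H_s=D(A^{s/2})$, with norm $\|\cdot\|_s$, and $V=H_1$. Then $V=H\cap H^1(\Omega)^2$, and $H_s\subset H^s(\Omega)^2$ for $0\le s\le2$. Let $B(u,w)$ be the projection of $(u\cdot\nabla)w$ onto $H$, and $B(u)=B(u,u)$. Since $B(u[f])=u[\{Gf,f\}]$, we have $B(\np\psi)=0$ for every mode. For smooth $w$ put $\cL_wy=B(w,y)+B(y,w)$. This operator generates a group on $H$ and on $V$.

System \eqref{ns}--\eqref{bc} reads $u'+\nu Au+B(u)=F+v$. We use the classical 2D theory \cite{Tem,Rod}. Weak solutions exist, are unique, and depend continuously on the initial state in $H$ and the force in $L^2(0,T;V')$, uniformly on bounded sets. For forces bounded in $H$, solutions with data bounded in $V$ stay bounded in $V$, and solutions with data bounded in $H$ are bounded in $V$ at each positive time.

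Fix $\nu$, $F$ and a space $E$ spanned by finitely many modes. Let $S^f_t$ be the solution map with $v$ replaced by a constant $f\in H$. Put $S_t=S^0_t$ and $\tau_fu=u+f$.

\section{Scaling Limits.}
\begin{Lemma}\label{L:scal}
Let $f\in V$ and $t>0$, and let $w\in D(A)$ be smooth on $\overline\Omega$. As $\delta\to0$, uniformly for $a\in[0,1]$ and on compact subsets of $H$:
\begin{enumerate}
\item[(i)] $S_\delta^{af/\delta}\to\tau_{af}$;
\item[(ii)] $\tau_{-\kappa w}S_\delta\tau_{\kappa w}\to\tau_{-aB(w)}$, where $\kappa=\sqrt{a/\delta}$;
\item[(iii)] $\tau_{-w/\delta}S_{t\delta}^{B(w)/\delta^2}\tau_{w/\delta}$ tends to the time-$t$ map of $y'+\cL_wy=-\nu Aw$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In each case we must solve
\[
y'+\nu Ay+B(y)+\kappa\cL_wy=F+g
\]
on an interval of length $O(\delta)$. In (i), $\kappa=0$ and $g=af/\delta$. In (ii), $g=-\kappa\nu Aw-\kappa^2B(w)$. In (iii), $\kappa=1/\delta$ and $g=-\kappa\nu Aw$. Thus $\kappa\delta$ and $\delta\|g\|_1$ are bounded.

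Let $Y'+\kappa\cL_wY=g$ with $Y(0)\in V$. Then $Y$ is bounded in $V$, and its final value tends to the claimed limit evaluated at $Y(0)$. The difference $r=y-Y$ satisfies
\[
\tfrac12\tfrac{d}{dt}\|r\|^2+\nu\|r\|_1^2\le C\kappa\|r\|^2+C_Y(1+\|r\|)\|r\|_1 .
\]
So at the final time $\|r\|\le C\|r(0)\|+o(1)$, with $C$ independent of $Y(0)$. Now let $Y(0)$ run over a fine finite net of the compact set.
\end{proof}

\section{The Cone and its Dual.}
\begin{Definition}
Let $P$ be a compact metric space. A continuous family of maps $\Xi_a:H\to H$, $a\in P$, is {\bf attainable in time $T\ge0$} if for every compact subset of $H$ and every $\varepsilon>0$ there are
\begin{itemize}
\item a time $T'>0$ with $|T'-T|<\varepsilon$, and
\item piecewise constant controls $v_a:[0,T']\to E$, continuous in $a$ for the $L^2$ norm,
\end{itemize}
such that $\|u(T')-\Xi_a(u(0))\|<\varepsilon$ for all $a\in P$ and all $u(0)$ in the compact set.
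\end{Definition}
Compositions of attainable families are attainable, and the times add. Limits of attainable families, uniform on compact sets and with convergent times, are attainable. Therefore
\[
\cC:=\{f\in H\mid(\tau_{af})_{a\in[0,1]}\text{ is attainable in time }0\}
\]
is a closed convex cone. By Lemma \ref{L:scal}(i) it contains $E$. Put
\[
\cC^*:=\{\ell\in H_{8/5}\mid(\ell,f)\ge0\text{ for all }f\in\cC\cap V\}.
\]
The exponent $8/5$ lies between $3/2$ and $5/3$. The upper bound is needed in the next proof, and the lower bound in Lemma \ref{L:stress}.

\begin{Proposition}\label{P:cone}
Let $w\in D(A)$ be smooth, with $\pm w\in\cC$.
\begin{enumerate}
\item[(a)] $-B(w)\in\cC$.
\item[(b)] If also $B(w)\in\cC$, then $e^{t\cL_w}\cC=\cC$ for all $t\in\R$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(c)] A field $f\in V$ belongs to $\cC$ if and only if $(\ell,f)\ge0$ for all $\ell\in\cC^*$.
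\end{enumerate}
\end{Proposition}
\begin{proof}
Part (a) is Lemma \ref{L:scal}(ii).

For $f\in\cC\cap V$, the family $(S_T^{af})_a$ is attainable in time $T$, as the limit of $(S_{T/n}\tau_{aTf/n})^n$. Indeed, after subtracting a sawtooth multiple of $f$ of size $O(1/n)$, the latter trajectory solves the equation with force $F+af$, up to an error $O(1/n)$ in $L^2(0,T;V')$.

Hence, under the hypothesis of (b), the affine map in Lemma \ref{L:scal}(iii) is attainable in time $0$. So is its inverse, which corresponds to $-w$. Conjugating $\tau_{af}$ by these maps gives (b).

By the Hahn-Banach theorem, (c) follows if we show that $f\in\cC$ whenever $f\in V$ is the $H_{-8/5}$-limit of fields $f_n\in\cC\cap V$. Fix $\delta>0$. Let $u$ and $u+d$ be the solutions with controls $af/\delta$ and $af_n/\delta$, and with the same datum in a bounded subset of $V$. The embedding $H^{1/3}\subset L^3$ gives $\|B(u,u')\|_{-4/3}\le C\|u\|_{1/3}\|u'\|_{1/3}$. Since $\frac12(\frac13+\frac85)<1$, Duhamel's formula yields, for $t\le\delta$,
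\[
\|d(t)\|_{1/3}\le C_\delta\|f_n-f\|_{-8/5}+C\int_0^t(t-s)^{-5/6}\bigl(\|u\|_{1/3}+\|d\|_{1/3}\bigr)\|d\|_{1/3}\,ds .
\]
By the singular Gronwall lemma and continuity, $d\to0$ uniformly as $n\to\infty$. Thus $(S_\delta^{af/\delta}S_\delta)_a$ is attainable in time $2\delta$. Let $\delta\to0$ and use Lemma \ref{L:scal}(i).
\end{proof}

\chapter{The Euler Equation Linearized at a Mode.}\label{Ch:lin}

In this chapter $\psi$ is a mode with eigenvalue $\lambda$, and $\Phi_t$ is the flow of $\np\psi$. Both are real analytic in $\Omega$. On complex-valued $L^2(\Omega)$ put
\[
X=\{\psi,\cdot\},\qquad U_tf=e^{tX}f=f\circ\Phi_t,\qquad Q=1-\lambda G,\qquad L=XQ .
\]
Then $X$ is skew-adjoint and $\cL_{\np\psi}u[f]=u[Lf]$. The operator $K:=L-X=-\lambda XG$ maps $L^2$ boundedly into $H^1$. By Duhamel's formula, so does $e^{tL}-U_t$.

\section{Streamlines.}
A \emph{twist annulus} is an open annulus in $\Omega$ with analytic coordinates $(y,\theta)$, where $y$ ranges over an interval not containing $0$ and $\theta\in\R/2\pi\mathbb Z$, in which $\Phi_t(y,\theta)=(y,\theta+ty)$. The area density in these coordinates depends only on $y$.

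\begin{Lemma}\label{L:stream}\ 
\begin{enumerate}
\item[(a)] Critical points of $\psi$ do not accumulate at $\partial\Omega$, and $\log|\nabla\psi|\in L^1(\Omega)$. If $\nabla\psi$ vanishes at a boundary point, then $\psi$ has opposite signs on two segments entering $\Omega$ from that point.
\item[(b)] If $\psi$ is not isochronous, then up to a null set $\Omega$ is a countable disjoint union of twist annuli.
\item[(c)] If $\psi$ is isochronous, then $\lambda=\lambda_1$ and $\lambda_1|\Omega|\ge8\pi$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Flatten the boundary conformally and reflect $\psi$ oddly. Carleman's strong unique continuation theorem shows that $\psi$ vanishes to finite order at each boundary point. The leading Taylor term there is harmonic and vanishes on the tangent line, so it is $c\operatorname{Im}z^n$ with $c\ne0$. This gives all the claims near $\partial\Omega$. In the interior, $\log|\nabla\psi|$ is locally integrable by analyticity.

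(b) By Sard's theorem almost every point lies on a regular closed streamline. These streamlines fill annuli carrying action-angle coordinates, with an analytic frequency. If the frequency is constant on an annulus, some $\Phi_t$ with $t>0$ is the identity there, hence everywhere. Otherwise it can serve as the coordinate $y$ away from a discrete set of streamlines.

(c) Let $\Phi_t=\mathrm{id}$ with $t>0$. At a critical point in $\overline\Omega$ the linearized flow is periodic. It is not trivial: otherwise $\np\psi$ would have a small Lipschitz constant nearby, and nonconstant orbits there could not close in time $t$. So the Hessian is definite. By the proof of (a), the point is interior. By the Poincar\'e-Hopf theorem there is only one such point, so $\psi$ has one sign, say positive.

All streamlines have the same minimal period $t_0$. Hence $|\{\psi>s\}|=t_0(M-s)$, where $M=\max\psi$. The isoperimetric and Cauchy-Schwarz inequalities give
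\[
4\pi|\Omega|\le\oint_{\partial\Omega}|\nabla\psi|^{-1}\oint_{\partial\Omega}|\nabla\psi|=t_0\lambda\int_\Omega\psi=\tfrac12\lambda|\Omega|^2.\qedhere
\]
\end{proof}

\section{Damped Functions.}
\begin{Definition}
A function $f\in L^2(\Omega)$ is {\bf damped by $\psi$} if, as $t\to+\infty$, we have $e^{tL}f\rightharpoonup0$ and $\|e^{tL}f-U_tf_+\|\to0$ for some $f_+\ne0$.
\end{Definition}
Let $\Sigma$ be the set of $(x,\xi)\in T^*\Omega$ such that $x$ lies in a twist annulus and $\xi\cdot\np\psi(x)\ne0$. If $\psi$ is not isochronous, $\Sigma$ is an open conic set of full measure.

\begin{Proposition}\label{P:scat}
Suppose $\psi$ is not isochronous. There is a bounded projection $\pac$ of $L^2(\Omega)$ with these properties.
\begin{enumerate}
\item[(a)] It preserves every closed subspace invariant under the group $e^{tL}$.
\item[(b)] Every nonzero element of its range is damped by $\psi$.
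\item[(c)] If $f_n\rightharpoonup0$ and $\pac f_n=0$, then every microlocal defect measure \cite{Ger} of $(f_n)$ vanishes on $\Sigma$.
\end{enumerate}
\end{Proposition}

We shall use two classical theorems.

\emph{Spectral theorem in Pontryagin spaces} \cite{Lan}. A self-adjoint operator in a Pontryagin space has finitely many non-real spectral points. For large $R$ it has a self-adjoint spectral projection for $\R\setminus[-R,R]$, which is a strong limit of contour integrals of the resolvent. The range of this projection is a Hilbert space for the indefinite product, and the operator is bounded on its kernel.

\emph{Pearson's theorem} \cite[Ch.~6]{Yaf}. Let $L$ and $X$ be skew-adjoint in two Hilbert spaces. Let $I$ be bounded from the first to the second, with $XI-IL$ of trace class. Then $\lim_{t\to+\infty}e^{-tX}Ie^{tL}f$ exists for every $f$ in the absolutely continuous subspace of $L$.

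\begin{Lemma}\label{L:HS}
The operators $(1\pm X)^{-1}G^{1/2}$ are Hilbert-Schmidt.
\end{Lemma}
\begin{proof}
Choose $t_0>0$ such that $|\Phi_tx-x|\ge\frac12|t||\nabla\psi(x)|$ for $|t|\le t_0$. The Fourier transform of $j(t)=e^{-|t|}(1-|t|/t_0)_+$ is at least $c/(1+\sigma^2)$. The kernel of $Ge^{-\varepsilon\Lambda}$ is nonnegative and at most the Green function, hence at most $C(1+|\log|x-x'||)$. Therefore
\begin{align*}
\sum_k\frac{e^{-\varepsilon\lambda_k}}{\lambda_k}\|(1\pm X)^{-1}\psi_k\|^2
&\le C\int j(t)\sum_k\frac{e^{-\varepsilon\lambda_k}}{\lambda_k}(U_t\psi_k,\psi_k)\,dt\\
&\le C\int j(t)\int_\Omega\bigl(1+|\log|\Phi_tx-x||\bigr)\,dx\,dt .
\end{align*}
This is finite by Lemma \ref{L:stream}(a). Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:scat}]
{\sc The projection.} The group $e^{tL}$ preserves the form $[f,g]=(Qf,g)$. The null space of this form is the eigenspace $E_\lambda$ of $\Lambda$, which $L$ annihilates. The quotient $L^2/E_\lambda$ is a Pontryagin space, in which $L$ induces a skew-adjoint operator $\hat L$. Let $\hat\pi$ be the spectral projection described above, and let $\hat f$ denote the class of $f$.

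The operator $L$ can be applied to classes. The $E_\lambda$-component of $Lf=XQf$ is $O(\|Qf\|)$, because modes are smooth. So
\[
\pi f:=L(\hat L^{-1}\hat\pi\hat f)
\]
is a bounded projection of $L^2$ that lifts $\hat\pi$ and commutes with $e^{tL}$, and $(1-\pi)L$ is bounded. On the range $H_\infty$ of $\pi$, the form $[\cdot,\cdot]$ is an equivalent scalar product, for which $e^{tL}$ is unitary. Let $\pac$ be $\pi$ followed by the orthogonal projection onto the absolutely continuous subspace of $H_\infty$.

The image in the quotient of a closed invariant subspace is invariant under the resolvent of $\hat L$. This holds far from the imaginary axis by Laplace transform, and then at all regular points off that axis by analytic continuation. It follows that the subspace is invariant under $\pi$, and so under $\pac$. This proves (a).

{\sc Proof of} (b). Take $I=(1+X)^{-1}Q(1+L)^{-2}:H_\infty\to L^2$. Since $XQ-QL=\lambda GL$,
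\[
XI-IL=\lambda\,\bigl[(1+X)^{-1}G^{1/2}\bigr]\bigl[G^{1/2}(1+L)^{-1}\bigr]\,L(1+L)^{-1}.
\]
The operator $(1+X)(1+L)^{-1}$ is bounded on $H_\infty$, so both brackets are Hilbert-Schmidt by Lemma \ref{L:HS}. Pearson's theorem applies.

For $f$ in the range of $\pac$ we have $e^{tL}f\rightharpoonup0$, and $I-(1+L)^{-3}$ is compact. Hence $U_{-t}e^{tL}(1+L)^{-3}f$ converges. By density, $U_{-t}e^{tL}f$ converges for every such $f$. The limit is nonzero if $f\ne0$, because $[e^{tL}f,e^{tL}f]$ is constant.

{\sc Proof of} (c). Work in a twist annulus, and let $(\eta,m)\in\R\times\mathbb Z$ be dual to $(y,\theta)$. Fix smooth compactly supported functions $\chi(y)$ and $\beta$, and an integer $M\ge1$. For $\|g\|\le1$, let $g_M$ be obtained from $g$ by the Fourier multiplier $\beta(\eta/m)1_{|m|\ge M}$, and put $f=\chi g_M$.

The flow shifts $\eta$ to $\eta+tm$, and $m^2+(\eta+tm)^2\ge c\,m^2(1+t^2)$ on the support of the multiplier. As $X=y\partial_\theta$, we get
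\[
\|U_tf\|_{H^{-2}}+\|XU_tf\|_{H^{-2}}\le\frac{C}{M(1+t^2)} .
\]
The identity $XG=GX+G[\Lambda,X]G$ and elliptic regularity show that $\|Kh\|\le C(\|h\|_{H^{-2}}+\|Xh\|_{H^{-2}})$ for $h$ supported in a fixed compact subset of $\Omega$. Thus $\int_0^\infty\|KU_tf\|\,dt\le C/M$. By Duhamel's formula,
\[
f^+:=\lim_{t\to+\infty}e^{-tL}\pi U_tf\quad\text{exists, and}\quad\|f^+-\pi f\|\le C/M .
\]
This limit intertwines the two groups, and the spectral measure of $f$ for $X$ is absolutely continuous. So $\pac f^+=f^+$.

Next, $f=Xf'$ with $\|f'\|\le C/M$. Hence $(1-\pi)f=(1-\pi)(L-K)f'=O(1/M)$, and so $\|f-f^+\|\le C/M$. Also $\|Gf\|\le C/M$. If $\pac f_n=0$, then $[f_n,f^+]=0$, and
\[
|(f_n,\chi g_M)|\le\bigl|[f_n,f-f^+]\bigr|+\lambda|(f_n,Gf)|\le C\|f_n\|/M ,
\]
uniformly in $g$. The frequencies $|m|<M$ contribute a compact operator. Letting $n\to\infty$ and then $M\to\infty$, we see that the defect measures vanish where $\chi(y)\beta(\eta/m)\ne0$. These sets cover $\Sigma$.
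\end{proof}

\chapter{Saturation.}\label{Ch:sat}

\section{A Criterion.}
Let $E$ be spanned by the modes $\psi^1,\dots,\psi^r$. A \emph{local symmetry} of these modes is a Euclidean motion $\gamma\ne\mathrm{id}$ such that, on some nonempty open subset of $\Omega\cap\gamma^{-1}\Omega$, we have $\psi^i\circ\gamma=(\det d\gamma)\,\psi^i$ for all $i$.

\begin{Theorem}\label{T:crit}
Suppose that:
\begin{enumerate}
\item[(D)] for one of the modes, $\psi$, the closed span of $\{e^{tL}\psi^i\mid t\in\R,\ 1\le i\le r\}$ contains a function damped by $\psi$;
\item[(S)] the modes have no local symmetry;
\item[(R)] if $\Omega$ is a disc, the rigid rotation of $\Omega$ is not orthogonal to $E$.
\end{enumerate}
Then $\cC=H$, for every $\nu>0$ and $F\in H$.
\end{Theorem}

The proof occupies this chapter. By Proposition \ref{P:cone}(c) it suffices to show that $\cC^*=\{0\}$. We keep the notation of Chapter \ref{Ch:lin} for the mode $\psi$ in (D). This mode is not isochronous, since $U_tf_+\rightharpoonup0$. There is also a mode $\psi'$ among the $\psi^i$ with
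\[
J:=\{\psi,\psi'\}\not\equiv0 ,
\]
since otherwise $e^{tL}$ would fix every $\psi^i$. Put
\[
\cW:=\{f\in C^\infty(\overline\Omega;\R)\mid f=0\text{ on }\partial\Omega,\ \pm u[f]\in\cC\}.
\]
This linear space contains the $\psi^i$. By Proposition \ref{P:cone}(b) it is invariant under the groups $e^{tL_i}$ attached to them. Since $\cC$ is closed, it is invariant under $L$ as well. Let $\Sl$ denote the symmetric gradient of $\ell$. Proposition \ref{P:cone}(a) gives
\begin{equation}\label{pos}
(\ell,w)=0,\qquad\int_\Omega\Sl\,w\cdot w=-(\ell,B(w))\ge0\qquad(\ell\in\cC^*,\ w\in u[\cW]).
\end{equation}

\section{The Poisson Algebra of the Modes.}
Let $\cG$ be the group of diffeomorphisms of $\overline\Omega$ generated by the flows of the fields $\np\psi^i$. Put $\cP_0=\{\psi^i\circ\Phi\mid\Phi\in\cG,\ 1\le i\le r\}$. Let $\cP$ be the closure in $C^\infty(\overline\Omega)$ of the span of $\cP_0$ and the constants. The flow of $\np\chi$ lies in $\cG$ for $\chi\in\cP_0$. Hence $\cP$ is $\cG$-invariant and closed under $\{\cdot,\cdot\}$. By Trotter's formula, the flow of $\np\chi$ lies in the $C^1$-closure $\overline{\cG}$ of $\cG$ for every $\chi\in\cP$.

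Let $\Omega_0$ be the set of $x\in\Omega$ at which the differentials $d\chi(x)$, $\chi\in\cP$, span the plane. It is open and $\cG$-invariant. It contains $\{J\ne0\}$, so it has full measure. We call its components \emph{cells}. The group $\cG$ acts transitively on each cell.

\begin{Lemma}\label{L:cells}
There are finitely many cells.
\end{Lemma}
\begin{proof}
Since $J$ is analytic, a compact subset of $\Omega$ meets only finitely many components of $\{J\ne0\}$ \cite{BM}, hence only finitely many cells. Suppose there are infinitely many cells. Then every collar of $\partial\Omega$ contains cells, and therefore regular closed streamlines of $\psi$. A thin collar contains no interior critical point. So such a streamline cannot bound a disc in the collar, and it meets every segment crossing the collar. By Lemma \ref{L:stream}(a), $\nabla\psi\ne0$ on $\partial\Omega$.

A thin collar is thus foliated by streamlines. Those that separate cells lie in $\{J=0\}$, so $J$ is flat on $\partial\Omega$. Write $\doteq$ for equality up to a function flat on $\partial\Omega$. Then $\psi'\doteq g(\psi)$ with $g$ smooth and $g(0)=0$. If $\lambda'$ is the eigenvalue of $\psi'$, taking Laplacians gives
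\[
g''(\psi)|\nabla\psi|^2\doteq\lambda\psi g'(\psi)-\lambda'g(\psi).
\]
No mode has zero Cauchy data. Applied to $\psi'$, this shows that $g'(0)\ne0$. It also shows that $\lambda\ne\lambda'$, for otherwise $\psi'=g'(0)\psi$ and $J\equiv0$. So the right side vanishes exactly to first order in $\psi$, and $|\nabla\psi|^2\doteq g_1(\psi)$ with $g_1$ smooth. Then the curvature $\pm\nabla\cdot(\nabla\psi/|\nabla\psi|)$ is constant on $\partial\Omega$, and $\Omega$ is a disc. In a disc $J$ is analytic across the boundary, so $J\equiv0$, a contradiction.
\end{proof}

\begin{Lemma}\label{L:jets}
At each $x\in\Omega_0$, every $3$-jet is the jet of an element of $\cP$.
\end{Lemma}
\begin{proof}
By transitivity it suffices to treat one point of each cell. In a twist annulus fix $y_0$ and put $t=2\pi/|y_0|$. The function
\[
(U_t-1)^n\psi'=t^n(y-y_0)^n\,\partial_\theta^n\psi'+O(|y-y_0|^{n+1})
\]
belongs to $\cP$. Since $J\not\equiv0$, we have $\partial_\theta^2\psi'\,\partial_\theta^3\psi'\ne0$ on a dense open subset of the cell. At each point $x$ of this subset, $(d\psi)^2$ and $(d\psi)^3$ are leading Taylor terms of elements of $\cP$.

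The quadratic leading terms at $x$ form a subalgebra $\mathfrak h_x$ of $\mathfrak{sl}_2$, and $\cG$ permutes these subalgebras. Squares of two independent covectors generate $\mathfrak{sl}_2$. So if $\mathfrak h_x\ne\mathfrak{sl}_2$, the line $\R\,d\psi$ is determined by $\mathfrak h_x$, and is therefore preserved by the flow of $\np\psi'$ on an open set. Differentiating along this flow gives $\{\psi,J\}=0$ there. Then $X^2\psi'=0$ in $\Omega$, whence $\|J\|^2=-(X^2\psi',\psi')=0$, which is false.

Thus $\mathfrak h_x=\mathfrak{sl}_2$. The cubic leading terms form a nonzero $\mathfrak h_x$-module, so they exhaust the cubic forms.
\end{proof}

For $z=(x,\xi)$ put $p_\chi(z)=\xi\cdot\np\chi(x)$. Call two nonzero covectors over $\Omega_0$ \emph{equivalent} if every $p_\chi$, $\chi\in\cP$, takes the same value at both. We write $\tilde\Phi$ for the cotangent lift of a diffeomorphism $\Phi$. Lifts of elements of $\overline\cG$ preserve equivalence.

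\begin{Lemma}\label{L:class}
Every equivalence class is a finite set $\{z_0,\dots,z_n\}$. There are a neighbourhood $N$ of the base point of $z_0$ and analytic embeddings $\gamma_0=\mathrm{id},\gamma_1,\dots,\gamma_n$ of $N$ into $\Omega_0$ with these properties.
\begin{enumerate}
\item[(a)] Each $\gamma_\alpha$ carries every field $\np\chi$, $\chi\in\cP$, to itself.
\item[(b)] For each nonzero covector $z$ over $N$ there are $\Phi\in\overline\cG$ and $c>0$ with $\tilde\Phi z_\alpha=\tilde\gamma_\alpha(cz)$ for all $\alpha$.
\item[(c)] For $\alpha\ge1$, the differential $d\gamma_\alpha$ is a similarity only on a null subset of $N$.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\sc Base points.} Put $\cP_x=\{\chi\in\cP\mid d\chi(x)=0\}$. For $z=(x,\xi)$, the space
\[
\mathfrak k=\{\chi\in\cP\mid p_{\{\chi,f\}}(z)=0\text{ for all }f\in\cP\}
\]
depends only on the class of $z$. Take linear coordinates $(s,\varsigma)$ centred at $x$ in which $p_\chi(z)=\partial_s\chi(x)$. By Lemma \ref{L:jets}, $\mathfrak k$ consists of the elements of $\cP$ of the form $c_0+c_1\varsigma^2+O(3)$. Brackets of two such elements vanish to third order, and one of them has leading term $\varsigma s^2$. Bracketing once more produces the quadratic terms $s^2$ and $s\varsigma$. Hence
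\[
\cP_x=\mathfrak k+\operatorname{span}\{\{\mathfrak k,\mathfrak k\},\cP\},
\]
and $\cP_x$ also depends only on the class of $z$.

Call $x,x'\in\Omega_0$ \emph{twins} if $\cP_x=\cP_{x'}$. In that case there is an invertible matrix $\mathsf M$ with $\np\chi(x')=\mathsf M\np\chi(x)$ for all $\chi\in\cP$. The class of $(x,\xi)$ consists of the covectors $(x',\mathsf M^{-T}\xi)$, one for each twin $x'$. The group $\cG$ preserves twins and the number $c=\det\mathsf M$. Since $\{f,\chi\}(\Phi x')=c\{f,\chi\}(\Phi x)$, differentiation along the flows shows that
\begin{equation}\label{osc}
\chi(\Phi x')-c\,\chi(\Phi x)\ \text{ does not depend on }\Phi\in\cG\qquad(\chi\in\cP).
\end{equation}

{\sc The maps $\gamma_\alpha$.} Let $x$ be the base point of $z_0$. Choose two elements of $\cP_0$ with independent differentials at $x$. Let $\Phi^\sigma$ be the composition of their flows for times $\sigma_1,\sigma_2$. For $\sigma$ in a small square, the points $\Phi^\sigma x$ form a neighbourhood $N$ of $x$. If $N$ is small, no two of its points are twins. Indeed, by Lemma \ref{L:jets} each is the only critical point in $N$ of some element of $\cP$.

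For a twin $x'$ of $x$ define $\gamma(\Phi^\sigma x)=\Phi^\sigma x'$. This map is analytic and sends each point to a twin. The $\sigma$-derivatives of $\Phi^\sigma$ are fields $\np\chi$ with $\chi\in\cP$, so $d\gamma$ is at each point the corresponding matrix $\mathsf M$. This gives (a), and shows that $\gamma$ has constant Jacobian $c$.

Since $N$ contains no pair of twins, $\gamma$ is injective, and different twins $x'$ give disjoint sets $\gamma(N)$. These sets have area $|c||N|$. By \eqref{osc}, $|c|$ is the ratio of the oscillations of $\psi$ on two cells. By Lemma \ref{L:cells} it takes finitely many positive values. So $x$ has finitely many twins.

{\sc Proof of} (b). First use $\Phi^\sigma$ to move $x$ to the base point $y$ of $z$. Then follow the flow of some $\chi\in\cP_y$ whose Hessian at $y$ is the identity. This flow fixes all twins of $y$ and rotates the covectors at $y$. It preserves equivalence, so (b) follows.

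{\sc Proof of} (c). If (c) fails, then by analyticity $\gamma=\gamma_\alpha$ is conformal or anticonformal on $N$. Its Jacobian $c$ is constant, so $\gamma$ is a similarity. By \eqref{osc}, $\psi^i\circ\gamma=c\psi^i+d_i$. Taking Laplacians gives $|c|(c\psi^i+d_i)=c\psi^i$, so $|c|=1$ and $d_i=0$. This contradicts (S).
\end{proof}

\section{Reynolds Stresses.}
We use semiclassical measures \cite[Ch.~5]{Zw} with small parameter $1/t$. A family $(f_t)$ in $L^2(\Omega)$ is \emph{tight with measure $\mu$} if it has semiclassical measure $\mu$ on $T^*\Omega$ as $t\to+\infty$, this measure does not charge the zero section, and its mass equals $\lim\|f_t\|^2$. The following facts are standard.
\begin{itemize}
\item A tight family tends weakly to zero, so compact operators send it to zero in norm.
\item Composition with a diffeomorphism $\Phi\in\cG$ transports $\mu$ by $\tilde\Phi^{-1}$.
\item Composition with the time-$s/t$ flow of $\np\chi$ acts, up to $o(1)$, as the operator with symbol $e^{isp_\chi}$.
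\end{itemize}

Let $\ell\in H^{8/5}(\Omega)^2$ and let $h>0$ be small. Write $p=p_\psi$, and put
\begin{align*}
q_h(f)&=\int_0^h\!\!\int_\Omega\Sl\,w_s\cdot\overline{w_s}\,dx\,ds,& w_s&=u[Le^{sL}f],\\
k_h(z)&=\int_0^h(p^2\Psi)(\tilde\Phi_{-s}z)\,ds,&\Psi(x,\xi)&=\frac{\Sl(x)\,\xi^\bot\cdot\xi^\bot}{|\xi|^4}.
\end{align*}
The gradient of $\ell$ need not be bounded. The average over $s$ compensates for this.

\begin{Lemma}\label{L:stress}
The quadratic form $q_h$ is continuous on $L^2(\Omega)$. The function $k_h$ agrees almost everywhere with a bounded continuous function on $T^*\Omega\setminus0$, homogeneous of degree zero, which we also call $k_h$. For a tight family with measure $\mu$,
\[
\lim_{t\to+\infty}q_h(f_t)=\int k_h\,d\mu .
\]
\end{Lemma}
\begin{proof}
Put $b=\np\psi$ and $\mathcal T=\np G\operatorname{div}$. Then $w_s=\mathcal T(bU_sf)+u[Xr_s]$, where $r_s=Qe^{sL}f-U_sf$ satisfies $\|r_s\|_{H^1}\le C\|f\|$.

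For smooth $\ell$ the lemma follows from the pseudodifferential calculus. Indeed $f\mapsto r_s$ is compact in $L^2$, and in the interior $\mathcal Tb$ has principal symbol $\pm p\,\xi^\bot/|\xi|^2$. By density it remains to prove that
\begin{equation}\label{bound}
|q_h(f)|\le C\|\ell\|_{H^{8/5}}\|f\|^2,\qquad\sup|k_h|\le C\|\ell\|_{H^{8/5}} .
\end{equation}

Extending $\Sl$ to the plane, we have $|\Sl|\le\varrho:=|x|^{-7/5}*g$ for some $g\ge0$ with $\|g\|_{L^2(\R^2)}\le C\|\ell\|_{H^{8/5}}$. For $x\in\Omega$ consider the measure
\[
m=\int_0^h|b(\Phi_{-s}x)|^2\,\delta_{\Phi_{-s}x}\,ds .
\]
For small $h$, the velocity along this piece of trajectory differs from $b(x)$ by at most $|b(x)|/2$. So $m$ gives mass at most $Cr$ to each disc of radius $r$. Therefore
\begin{equation}\label{trace}
\int\varrho\,dm\le\|g\|\,\bigl\||x|^{-7/5}*m\bigr\|=C\|g\|\Bigl(\iint\frac{dm\,dm}{|x'-x''|^{4/5}}\Bigr)^{1/2}\le C\|g\| ,
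\end{equation}
uniformly in $x$. This bounds $k_h$.

The operator $\mathcal T$ is bounded on $L^2$, and its kernel is $O(|x-x'|^{-2})$ off the diagonal. By Stein's theorem \cite{St}, such an operator is bounded on $L^2(|x-x_0|^{-\beta}dx)$ for $|\beta|<2$, uniformly in $x_0$. By superposition $\mathcal T$ is bounded on $L^2(\varrho\,dx)$. With \eqref{trace} this gives
\[
\int_0^h\!\!\int\varrho\,|\mathcal T(bU_sf)|^2\le C\int_0^h\!\!\int\varrho\,|b|^2|f\circ\Phi_s|^2\le C\|g\|\|f\|^2 .
\]
Finally $\|u[Xr_s]\|_{L^4}\le C\|f\|$ and $\Sl\in L^2$. This proves \eqref{bound}.
\end{proof}

\section{Saturation in One Cell.}
\begin{Proposition}\label{P:cell}
There is a cell $O$ on which $\Sl=0$ for every $\ell\in\cC^*$.
\end{Proposition}
\begin{proof}
Let $\overline\cW$ be the closed complex span of $\cW$ in $L^2$. By (D) it contains a damped function $f$, and then it contains $f_t:=e^{tL}f=U_tf_++o(1)$. On each twist annulus write $f_+=\sum_ma_m(y)e^{im\theta}$, so that
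\[
U_tf_+=\sum_ma_m(y)e^{im\theta}e^{itmy}.
\]
Weak convergence to zero forces $a_0=0$. Hence $(f_t)$ is tight, and on each annulus its measure is $\mu=\sum_{m\ne0}|a_m(y)|^2dx\otimes\delta_{\xi=m\,dy}$. This measure is nonzero and is carried by $T^*\Omega_0\setminus0$. Choose a cell $O$ with $\mu(T^*O)>0$. Fix $\ell\in\cC^*$. By \eqref{pos} and Lemma \ref{L:stress}, $q_h\ge0$ on $\overline\cW$.

{\sc Localization.} A product $g$ of operators $e^{t_jL_{i_j}}$ preserves $\overline\cW$. It differs by a compact operator from composition with the corresponding element of $\cG$. Also $e^{(s/t)L_i}$ differs by $O(1/t)$ from the corresponding transport operator. So on tight families $g\,e^{(s/t)L_i}g^{-1}$ acts as the operator with symbol $e^{isp_\chi}$, and every $\chi\in\cP_0$ arises in this way.

Take linear combinations of products of these operators, and then apply one more $g$. We obtain tight families in $\overline\cW$ with measure $\tilde\Phi_*(|Z|^2\mu)$. Here $\Phi\in\cG$ is arbitrary, and $Z$ is any trigonometric polynomial in finitely many $p_\chi$, $\chi\in\cP_0$. By Lemma \ref{L:stress},
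\[
\int(k_h\circ\tilde\Phi)\,|Z|^2\,d\mu\ge0 .
\]
Fix a countable dense subset of $\cP_0$. By density in $L^2(\mu)$, the inequality extends to every bounded $Z$ measurable with respect to the corresponding $p_\chi$. Disintegrate $\mu$ along the level sets of these functions, which are the equivalence classes. Use a countable dense set of $\Phi$, rational $h$, and the continuity of $k_h$. We find a class $\{z_0,\dots,z_n\}$, with $z_0$ over $O$, and weights $m_\alpha\ge0$, with $m_0>0$, such that
\begin{equation}\label{atoms}
\sum_\alpha m_\alpha\,k_h(\tilde\Phi z_\alpha)\ge0\qquad\text{for all }\Phi\in\overline\cG\text{ and all small rational }h .
\end{equation}
Moving the class by $\cG$, we may place $z_0$ over any prescribed point of $O$.

{\sc Separation of the points.} Take $N$ and $\gamma_\alpha$ from Lemma \ref{L:class}, and put $\Theta=\sum m_\alpha\Psi\circ\tilde\gamma_\alpha$. By part (b) of that lemma and \eqref{atoms}, $\sum m_\alpha k_h\circ\tilde\gamma_\alpha\ge0$ over $N$. By part (a), $\tilde\gamma_\alpha$ preserves $p$ and commutes locally with $\tilde\Phi_s$. Dividing by $h$ and letting $h\to0$, we get $p^2\Theta\ge0$ almost everywhere. So for almost every $x\in N$ we have $\Theta(x,\xi)\ge0$ for all $\xi\ne0$.

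Write $\zeta=\xi_1+i\xi_2$. Since $\Sl$ is traceless, $\Psi(x,\xi)=\operatorname{Re}(\sigma(x)\zeta^{-2})$, where the complex number $\sigma(x)$ vanishes exactly when $\Sl(x)$ does. On the circle $|\zeta|=1$, the matrix $d\gamma_\alpha(x)^{-T}$ acts by $\zeta\mapsto a_\alpha\zeta+b_\alpha\zeta^{-1}$, with $|a_\alpha|\ne|b_\alpha|$. Put $\sigma_\alpha=\sigma(\gamma_\alpha x)$. Then on this circle
\[
2\Theta=\sum_\alpha m_\alpha\left[\frac{\sigma_\alpha}{(a_\alpha\zeta+b_\alpha\zeta^{-1})^2}+\frac{\bar\sigma_\alpha}{(\bar a_\alpha\zeta^{-1}+\bar b_\alpha\zeta)^2}\right].
\]
Each fraction has mean zero on the circle, as its geometric series shows. Since $\Theta\ge0$, it vanishes on the circle. So the rational function on the right vanishes identically.

By Lemma \ref{L:class}(c), for almost every $x$ we have $a_\alpha b_\alpha\ne0$ for all $\alpha\ge1$. The corresponding terms are bounded as $\zeta\to0$. The remaining term is $m_0(\sigma_0\zeta^{-2}+\bar\sigma_0\zeta^2)$. Hence $\sigma_0=0$, that is, $\Sl(x)=0$.
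\end{proof}

\section{Leaving the Cell.}
We now finish the proof of Theorem \ref{T:crit}. Fix a disc $D$ with $\overline D\subset O$. Let $\mathcal R=\operatorname{span}\{1,x_1,x_2,|x|^2\}$ be the space of stream functions of rigid motions, and put
\[
\cD=\{\omega\in C_c^\infty(D)\mid\omega\perp\mathcal R\}.
\]
By Proposition \ref{P:cell}, the stream function of each $\ell\in\cC^*$ agrees on $D$ with an element of $\mathcal R$. Hence $\cD\subset\cW$, by Proposition \ref{P:cone}(c). If $\Omega$ is a disc, let $\rho_0=G1\in\mathcal R$, so that $\np\rho_0$ is its rigid rotation. Otherwise let $\rho_0=0$.

\begin{Lemma}\label{L:rigid}
Let $\rho\in\mathcal R$ satisfy $\int\rho\{G\omega,\omega\}\le0$ for all $\omega\in\cD$. Then $\rho\in\R+\R\rho_0$, and these integrals all vanish.
\end{Lemma}
\begin{proof}
Put $r=\np\rho$ and $\varphi=G\omega$. Since $r$ is a rigid motion, integration by parts gives
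\[
\int\rho\{\varphi,\omega\}=\int(r\cdot\nabla\varphi)\Lambda\varphi=-\frac12\oint_{\partial\Omega}(r\cdot\bn)(\partial_\bn\varphi)^2 .
\]
If $g\in L^2(\partial\Omega)$ is orthogonal to all the traces $\partial_\bn\varphi$, its harmonic extension is orthogonal to $\cD$, and so is affine. Thus the closure of these traces has finite codimension in $L^2(\partial\Omega)$, and the hypothesis forces $r\cdot\bn\ge0$. As $\oint r\cdot\bn=0$, the field $r$ is tangent to $\partial\Omega$. Either $r=0$, or $\Omega$ is a disc and $r$ is a rotation about its centre.
\end{proof}

Let $\omega\in\cD$, $\varphi=G\omega$ and $w=u[\omega]$. By \eqref{pos} and Lemma \ref{L:rigid}, $(\ell,B(w))=0$ for every $\ell\in\cC^*$. So $\{\varphi,\omega\}\in\cW$. By Proposition \ref{P:cone}(b), $\cW$ is invariant under the group generated by
\[
L_wf=\{\varphi,f\}+\{Gf,\omega\},\qquad\text{whose adjoint is}\qquad L_w^*\chi=-\{\varphi,\chi\}+G\{\omega,\chi\}.
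\]
Note that $L_w^*\rho_0=0$, because rotations of a disc commute with $G$. So the space
\[
Y:=\cW^\perp+\R\rho_0\subset L^2(\Omega;\R)
\]
is invariant under the adjoint group.

An element of $\cW^\perp$ is orthogonal to $\cD$, so it agrees on $D$ with an element of $\mathcal R$. It is also orthogonal to all the $\{\varphi,\omega\}$. By Lemma \ref{L:rigid}, every $\chi\in Y$ can therefore be written $\chi^\circ+a\rho_0$, with $\chi^\circ\in Y$ constant on $D$.

Apply this to $\chi_t=e^{-tL_w^*}\chi$. As $\{\omega,\chi_t^\circ\}=0$, we have $\partial_t\chi_t=\{\varphi,\chi^\circ_t\}$ in the weak sense. The right side vanishes on $D$, so the coefficient of $\rho_0$ does not depend on $t$. Hence $\chi^\circ_t$ is $\chi^\circ$ composed with the flow of $w$. It follows that $\chi^\circ$ is constant on $\Phi(D)$ for every $\Phi$ in the group generated by the flows of the fields $u[\omega]$, $\omega\in\cD$.

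These fields span the plane at every $x\in\Omega$. Otherwise some directional derivative in $x$ of the Green function $G(x,\cdot)$ would be affine on $D$. It would then be affine on $\Omega\setminus\{x\}$, although it is singular at $x$. So the group is transitive on $\Omega$, and $\chi^\circ$ is constant on $\Omega$.

By \eqref{pos}, the stream function of any $\ell\in\cC^*$ lies in $\cW^\perp$. Thus $\ell$ is a multiple of $\np\rho_0$. It is also orthogonal to $E$, so $\ell=0$ by (R). Theorem \ref{T:crit} is proved.\qed

\chapter{Controllability.}\label{Ch:end}

\section{Observed Component and $L^2$-Approximation.}
\begin{Proposition}\label{P:ctrl}
A finite set of modes satisfying (D), (S) and (R) is controlling.
\end{Proposition}
\begin{proof}
Take data as in Definition \ref{D:ctrl}. Let $P$ be the closed ball of radius $\varepsilon/2$ in the range of $\Pi$. Since $\cC=H$, the family of translations by $u_1-S_Tu_0+a$, $a\in P$, is attainable in time $0$: compose translations along a basis.

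Approximate this family on the compact set $\{S_tu_0\mid0\le t\le T\}$ by controls of small duration $T'$. Apply them after using the zero control on $[0,T-T']$. We obtain final states $u_a(T)$, continuous in $a$, with $\|u_a(T)-u_1-a\|<\varepsilon/2$. By Brouwer's theorem the map $a\mapsto a-\Pi(u_a(T)-u_1)$ has a fixed point in $P$. The corresponding control has the required properties.
\end{proof}

\section{Looking for Controlling Sets.}
\begin{Lemma}\label{L:sym}
Modes with a local symmetry have a common rotation or a common nodal arc in $\Omega$.
\end{Lemma}
\begin{proof}
By analyticity, the relations $\psi^i\circ\gamma=(\det d\gamma)\psi^i$ hold on a whole component $N$ of $\Omega\cap\gamma^{-1}\Omega$. If $N\ne\Omega$, then $\Omega\cap\partial N$ contains an arc of $\gamma^{-1}(\partial\Omega)$, and all the modes vanish on it. If $N=\Omega$, then $\gamma\Omega=\Omega$ by comparison of areas. So $\gamma$ is either a common rotation or a reflection. In the second case all the modes vanish on the axis.
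\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sym}]
Suppose the modes have a common rotation, and take $F=0$ and $u_0=0$. By uniqueness every trajectory is invariant under that rotation. So the modes are not controlling.

For the converse, let $\psi$ be a mode that is not isochronous. We claim that the set $\mathcal K=\{k\mid\pac\psi_k=0\}$ has density zero. Let $Z$ be a pseudodifferential operator of order zero, with kernel compactly supported in $\Omega\times\Omega$. Choose its principal symbol with values in $[0,1]$, supported in $\Sigma$, and with mean at least $1-\varepsilon$ over the unit cosphere bundle. Put $c_k=1-\operatorname{Re}(Z\psi_k,\psi_k)$.

By G{\aa}rding's inequality, $\liminf c_k\ge0$. By Proposition \ref{P:scat}(c), $c_k\to1$ along $\mathcal K$. The local Weyl law \cite{GL} says that the Ces\`aro means of $(Z\psi_k,\psi_k)$ converge to the mean of the principal symbol. So those of $c_k$ have a limit at most $\varepsilon$. Hence $\mathcal K$ has upper density at most $\varepsilon$, which proves the claim.

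For $k\notin\mathcal K$, condition (D) holds for any set containing $\psi$ and $\psi_k$, by Proposition \ref{P:scat}(a),(b). Take $\psi=\psi_2$, $\psi_1$ and $\psi_j$ in parts (a), (b) and (c) respectively, using Lemma \ref{L:stream}(c). Condition (S) follows from Lemma \ref{L:sym}, since $\psi_1$ has no nodal arc. Condition (R) is void in (c). It holds in (a) and (b) because $(\np\psi_1,\np G1)=\int\psi_1\ne0$. Now apply Proposition \ref{P:ctrl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}]
With one mode, $F=0$ and $u_0=0$, the trajectory stays on the line $E$, because $B$ vanishes on it. So one mode is never controlling.

Let $\pac$ and $\Sigma$ be attached to $\psi_2$, which is not isochronous. By Courant's theorem $\psi_2$ has exactly two nodal domains. As $\Omega$ is simply connected, the Jordan curve theorem shows that the nodal set $\mathcal N\subset\Omega$ is a connected analytic curve without singular points. A mode vanishing on an arc of $\mathcal N$ therefore vanishes on all of $\mathcal N$.

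Let $\Gamma$ be the group of rotations preserving $\Omega$ and $\psi_2$. It is cyclic of finite order $n$. If $\Omega$ is a disc then $n=1$, since $\psi_2$ has angular number one. Let $\Pi_\Gamma$ be the real orthogonal projection of $L^2$ onto the sum of the eigenspaces of a generator of $\Gamma$ for the eigenvalues $e^{\pm2\pi i/n}$. It commutes with $\Lambda$. No nonzero function in its range is invariant under a nontrivial element of $\Gamma$. Choose a point $x_*\in\mathcal N$ fixed by no nontrivial element of $\Gamma$. If $\Omega$ is a disc, take $x_*$ to be its centre.

For each eigenvalue $\lambda$, let $e_\lambda\in E_\lambda$ represent evaluation at $x_*$ on $E_\lambda$. Let $a\ne0$ be a smooth real function supported in a short interval of small positive radii, and put
\[
f_N(x)=a(|x-x_*|)\cos(N|x-x_*|).
\]
By the mean value formula for the Helmholtz equation, the projection of $f_N$ onto $E_\lambda$ is a multiple of $e_\lambda$. So $\Pi_\Gamma f_N$ is a series in the functions $\Pi_\Gamma e_\lambda$.

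The sequence $\Pi_\Gamma f_N$ tends weakly to zero, and near $x_*$ it is a fixed nonzero multiple of $f_N$. There its defect measure has density proportional to $a^2$ and is carried by the directions $\pm(x-x_*)$. This measure charges $\Sigma$. Otherwise $\psi_2$ would be radial about $x_*$, and a radial solution of the Helmholtz equation that vanishes at its centre is zero.

Removing finitely many terms of the series does not change the defect measure. By Proposition \ref{P:scat}(c), there are thus infinitely many $\lambda$ for which the mode $\psi=\Pi_\Gamma e_\lambda$ satisfies $\pac\psi\ne0$. For each of them we check the three conditions for $\{\psi_2,\psi\}$.

Condition (D) holds by Proposition \ref{P:scat}(a),(b). The two modes have no common rotation, by the choice of $\Pi_\Gamma$. They have no common nodal arc, because $\psi(x_*)=(\Pi_\Gamma e_\lambda,e_\lambda)=\|\psi\|^2\ne0$. So (S) holds by Lemma \ref{L:sym}. Finally, if $\Omega$ is a disc then $\psi$ is radial, and
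\[
(\np\psi,\np G1)=\int_\Omega\psi=-\frac1\lambda\oint_{\partial\Omega}\partial_\bn\psi\ne0 ,
\]
which is (R). By Proposition \ref{P:ctrl}, the pair $\{\psi_2,\psi\}$ is controlling.
\end{proof}

\end{document}
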